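\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\BC}{\mathrm{BC}^{\infty}}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\begin{document}

\title[Two squares and flat submersions]
{Two Smooth Squares Suffice on the Line, and Submersions onto Curves are Flat}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every nonnegative $C^\infty$ function on the real line is
a sum of two squares of $C^\infty$ functions. The same method yields a
factorization theorem for smooth curves of matrices. We use it to
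determine the submersions $M\to N$ for which $C^\infty(M)$ is a flat
$C^\infty(N)$-module: either $\dim N\le1$, or the fibers are finite sets
of bounded cardinality. In particular, flatness always holds over a
curve and can fail over a surface.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a nonnegative $C^\infty$ function on $\R$. Near a point where
$f$ does not vanish to infinite order, Taylor's theorem shows that $f$
is the square of a smooth function. At a zero of infinite order this can
fail, and Glaeser \cite{Gl} found an $f$ with no square root of class
$C^2$. By analogy with Hilbert's seventeenth problem, one asks whether
$f$ is at least a \emph{sum} of squares of smooth functions.

Sums of squares of limited smoothness have been a tool in partial
differential equations since the work of Fefferman and Phong \cite{FP}.
The best result we know on the line is due to Bony \cite{Bo}: for each
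finite $m$, the function $f$ is a sum of two squares of $C^m$ functions.
The decomposition depends on $m$, so the case $m=\infty$ does not follow.
In several variables there are obstructions; see Bony, Broglia,
Colombini and Pernazza \cite{BBCP}. Counterexamples on the line,
attributed to P.~Cohen and D.~Epstein, are mentioned in the literature
(see \cite{BCR,Br}). To our knowledge none has been published, and the
question has remained open.

Zeros of infinite order are also the difficulty in a second question. A
smooth morphism of algebraic varieties is flat. If $\pi\colon M\to N$ is
a submersion of manifolds, is $C^\infty(M)$ flat over $C^\infty(N)$?
This has been asked on MathOverflow \cite{MO}, and Zeng \cite{Ze} has
recently shown that flatness fails in target dimension at least three.
We know of no result that decides dimensions one and two.

We answer both questions. First, every nonnegative smooth function on
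the line is a sum of two squares of smooth functions
(Theorem~\ref{t:squares}). Glaeser's example shows that two is optimal.

Second, every submersion onto a one-dimensional manifold is flat, while
no submersion with positive-dimensional fibers onto a surface is flat.
Theorem~\ref{t:flat} gives the complete classification. Along the way we
find that the ring $C^\infty(\R)$ has weak global dimension two.

Our starting point is the proof by Drager, Lee, Park and Richardson
\cite{DLPR} that smooth distributions are finitely generated. They
assemble countably many local objects into finitely many global ones,
choosing weights so that the $m$th piece is at most $2^{-m}$ in the $m$th
norm. They need only pointwise spans, which positive weights preserve.
We need exact identities, which weights would destroy. We therefore move
the free constants out of the pieces and into the \emph{scale} at which
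the line is cut up. The pieces then satisfy the same $2^{-m}$ estimate
without being rescaled in size.

Cutting up the line at a scale set by the size of a function is the
Calder\'on--Zygmund method of \cite{FP,Bo}, where the order is fixed.
Here the order tends to infinity as the scale tends to zero, at a rate
adapted to the function. The lemmas of Section~\ref{s:roots} that remove
roots are quantitative one-variable forms of Malgrange's preparation and
division theorems \cite{Ma}, proved with almost analytic extensions in
the spirit of Nirenberg \cite{Ni}.

\section{Precise Formulations}

Manifolds are nonempty, Hausdorff, second countable, of constant
dimension and without boundary. Smooth means $C^\infty$.

For a smooth function $f$ from an interval to a Banach space $Y$, put
\[
\norm{f}_m=\max_{j\le m}\,\sup\abs{f^{(j)}}.
\]
The functions on $\R$ for which all these norms are finite form a
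Fr\'echet space $\BC(\R;Y)$. Finite products of Banach spaces carry the
maximum norm. If $P$ is a polynomial with coefficients in $Y$, then
$\abs P$ is the largest norm of a coefficient. We write
\[
J=[-1,1],\qquad J'=[-\tfrac12,\tfrac12].
\]

The principle used in \cite{DLPR} is the following. If $f_1,f_2,\dots$
lie in a Fr\'echet space with increasing seminorms $p_1,p_2,\dots$, and
if $\eps_i\,p_i(f_i)\le2^{-i}$, then $\sum\eps_if_i$ converges. We record
two standard consequences.

\begin{lem}\label{l:weights}
\begin{enumerate}
\item If $f\in C^\infty(\R)$, there is a smooth $w>0$ with
$w^2f\in\BC(\R;\R)$.
\item If $W\subseteq N$ is open and $h\colon W\to\R^k$ is smooth, there
is $w\in C^\infty(N)$, positive on $W$ and zero elsewhere, such that $wh$
extends smoothly by zero.
\end{enumerate}
\end{lem}

\begin{proof}
For (2), take bump functions $\psi_i\ge0$ with compact support in $W$
whose positivity sets cover $W$. Apply the principle to the pairs
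$(\psi_i,\psi_ih)$ and put $w=\sum\eps_i\psi_i$. For (1), do the same in
$\BC$, so that both $w$ and $wf$ lie in $\BC$.
\end{proof}

\begin{defn}
A smooth function $\beta\colon[-2,2]\to Y$ is
\textbf{$(d,L,\eps)$-polynomial with model $P$} if $P$ is a nonzero
polynomial of degree less than $d$ and $\norm{\beta-P}_L\le\eps\abs P$.
\end{defn}

Let $N$ be a manifold or an interval, and let $X$ be a Fr\'echet space.
A \textbf{closed subbundle} of $N\times X$ is a closed subset whose
fibers are linear subspaces. Their dimensions may vary. The cosmooth
subbundles of \cite{DLPR} are examples. A continuous function that is a
section of a closed subbundle on a dense set is a section everywhere.

\begin{defn}
Let $G\subseteq N\times\R^k$ and $H\subseteq N\times X$ be closed
subbundles. A smooth map $b=(b_1,\dots,b_k)\colon N\to X^k$
\textbf{belongs to $(G,H)$} if each $b_i$ is a section of $H$, and
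$\sum a_ib_i(x)=0$ whenever $a$ annihilates $G_x$. A
\textbf{factorization of length $s$} of $b$ is an identity
\[
b=\sum_{j=1}^s e_jc_j,
\]
where the $e_j$ are smooth sections of $G$ and the $c_j$ are smooth
sections of $H$. We use the same words over $\C$.
\end{defn}

Finally, recall the equational criterion for flatness
\cite[Theorem~7.6]{Mat}. A module $B$ over a commutative ring $A$ is flat
if and only if, whenever $a\in A^k$ and $b\in B^k$ satisfy $a\cdot b=0$,
one can write $b$ as a finite sum $\sum e_jc_j$ with $c_j\in B$,
$e_j\in A^k$ and $a\cdot e_j=0$.

\section{A scale adapted to a smooth function}

Put $d_m=2m+4$. In the next proposition, $L_m$ and $\eps_m$ will be the
hypotheses of a local construction with $C^m$ estimates, and $K_m$ will
be the constant in those estimates.

\begin{prop}\label{p:scale}
Let $\ell\ge1$. For each $m\ge\ell$, let an integer $L_m\ge d_m$ and
numbers $0<\eps_m\le1$ and $K_m>0$ be given. There is a constant $C$,
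depending only on these data, with the following property.

If $b\in\BC(\R;Y)$ and $\norm b_{L_\ell}\le1$, there are a $1$-Lipschitz
function $\rho\colon\R\to[0,1]$ and an integer-valued function
$m(x)\ge\ell$ on $\Omega=\{\rho>0\}$ such that:
\begin{enumerate}
\item $b=0$ off $\Omega$, and $m(x)\to\infty$ as $\rho(x)\to0$.
\item For $x\in\Omega$ and $m=m(x)$, the function $b_x(t)=b(x+\rho(x)t)$
is $(d_m,L_m,\eps_m)$-polynomial with some model $P_x$.
\item The number $K_m\abs{P_x}^{1/2}\rho(x)^{-m}$ is at most $2^{-m}$ if
$m>\ell$, and at most $C$ if $m=\ell$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lagrange interpolation, there is $\Gamma_m$ such that a polynomial $P$
of degree less than $d_m$ that is bounded by $2^{d_m}+1$ on $J$ has
$\abs P\le\Gamma_m$.

Put $A_\ell=4d_\ell/\eps_\ell$. Choose $A_{\ell+1},A_{\ell+2},\dots$ in
turn, so large that the numbers $r_m=(A_{m-1}/A_m)^{1/2}$ are less than
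$1$, decrease strictly to $0$, and satisfy
\begin{equation}\label{e:A}
\norm b_{L_m}\le\frac{\eps_mA_m}{4d_m},\qquad
K_m(\Gamma_mA_{m-1})^{1/2}\,r_m\le2^{-m}.
\end{equation}
The first inequality also holds for $m=\ell$. Set $r_\ell=\infty$ and
\[
\omega(r)=\min_{m\ge\ell}A_mr^{d_m}.
\]
For $r>0$ the minimum is attained at the index $m$ with
$r_{m+1}<r\le r_m$, which we call the \textbf{level} of $r$. The function
$\omega$ is an increasing homeomorphism of $[0,\infty)$, and
$\omega(1)=A_\ell\ge1$. Define
\[
\rho(x)=\sup_{y\in\R}\bigl(\omega^{-1}(\abs{b(y)})-\abs{x-y}\bigr),
\]
and let $m(x)$ be the level of $\rho(x)$. Then $\rho$ is $1$-Lipschitz
with values in $[0,1]$, and
\begin{equation}\label{e:major}
\abs{b(y)}\le\omega\bigl(\rho(x)+\abs{x-y}\bigr)\qquad(x,y\in\R).
\end{equation}
For each $x\in\Omega$, equality holds for some $y$. Taking $y=x$ in
\eqref{e:major} gives (1).

Fix $x\in\Omega$, and write $\rho=\rho(x)$ and $m=m(x)$. Let $P_x$ be the
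Taylor polynomial of $b_x$ at $0$ of degree $d_m-1$. For
$d_m\le j\le L_m$, inequality \eqref{e:A} gives
\[
\abs{b_x^{(j)}}\le\norm b_{L_m}\rho^{d_m}\le\frac{\eps_m\omega(\rho)}{4d_m}.
\]
Since $2^i/i!\le2$ for all $i$, Taylor's theorem on $[-2,2]$ yields
\begin{equation}\label{e:rem}
\norm{b_x-P_x}_{L_m}\le\frac{\eps_m\omega(\rho)}{2d_m}.
\end{equation}

Next we bound $\abs{P_x}$ from below. Take $y$ giving equality in
\eqref{e:major}, put $r=\rho+\abs{x-y}$, and let $n\le m$ be the level of
$r$. Since $\norm b_{d_n}\le A_n/2$, we have
\[
A_nr^{d_n}=\abs{b(y)}\le
\sum_{j<d_n}\frac{\abs{b^{(j)}(x)}}{j!}r^j+\frac12A_nr^{d_n}.
\]
Some term of the sum is therefore at least $A_nr^{d_n}/(2d_n)$. For that
$j$,
\[
\abs{P_x}\ge\frac{\abs{b^{(j)}(x)}}{j!}\rho^j
\ge\frac{A_nr^{d_n-j}\rho^j}{2d_n}
\ge\frac{A_n\rho^{d_n}}{2d_m}\ge\frac{\omega(\rho)}{2d_m}.
\]
Together with \eqref{e:rem}, this proves (2).

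On $J$ we have $\abs{b_x}\le\omega(2\rho)\le2^{d_m}\omega(\rho)$, so
$\abs{P_x}\le\Gamma_m\omega(\rho)$. If $m>\ell$, then
$\omega(\rho)\le A_{m-1}\rho^{2m+2}$ and $\rho\le r_m$. Hence
\[
K_m\abs{P_x}^{1/2}\rho^{-m}\le K_m(\Gamma_mA_{m-1})^{1/2}\rho\le2^{-m}.
\]
If $m=\ell$, the left side is at most
$C=K_\ell(\Gamma_\ell A_\ell)^{1/2}$.
\end{proof}

We now cut $\Omega$ into pieces. On each component of $\Omega$, the
integral $\int dx/\rho$ diverges at both ends. Choose an increasing
sequence $(x_i)_{i\in\mathbb Z}$ in the component with
$\int_{x_i}^{x_{i+1}}dx/\rho=1/4$, and call these points the
\textbf{grid}. Put $\rho_i=\rho(x_i)$ and $m_i=m(x_i)$. Since
$\abs{\rho(x)-\rho_i}\le\abs{x-x_i}$, the distance from $x_i$ to either
neighbor lies between $(1-e^{-1/4})\rho_i$ and $(e^{1/4}-1)\rho_i$. Thus
\begin{equation}\label{e:grid}
\rho_i/5\le\abs{x_{i\pm1}-x_i}\le\rho_i/3.
\end{equation}

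There are smooth functions $\chi_i$, with compact support in
$(x_{i-1},x_{i+1})$, such that on $\Omega$
\begin{equation}\label{e:chi}
\sum\chi_i^2=1,\qquad\abs{\chi_i^{(j)}}\le C_j\rho_i^{-j},
\end{equation}
with absolute constants $C_j$. On $[x_i,x_{i+1}]$, take
$\chi_i=\cos\varphi$ and $\chi_{i+1}=\sin\varphi$, where $\varphi$ is a
rescaled copy of a fixed function that goes from $0$ to $\pi/2$ and is
constant near the endpoints.

\begin{lem}\label{l:glue}
Let $h$ be a function with values in a Banach space that is smooth on
$\Omega$ and zero elsewhere. Suppose each $x\in\Omega$ lies in an
interval $[x_{i-1},x_{i+1}]$ such that either $m_i=\ell$, or
$\abs{h^{(j)}(x)}\le2^{-m_i}$ for all $j\le m_i$. Then $h$ is smooth on
$\R$, and all its derivatives vanish off $\Omega$.
\end{lem}

\begin{proof}
Let $h_j$ be $h^{(j)}$ on $\Omega$ and zero elsewhere. Suppose
$x\in\Omega$ tends to a point $p\notin\Omega$. By \eqref{e:grid},
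$\rho_i\le\frac32\rho(x)\to0$, so $m_i\to\infty$ and $h_j(x)\to0$. Thus
each $h_j$ is continuous. Let $x'$ be the endpoint of the component of
$x$ on the side of $p$. Then
\[
\abs{h_j(x)}\le\abs{x-x'}\sup_{[x',x]}\abs{h_{j+1}}=o(\abs{x-p}).
\]
Hence $h_j'=h_{j+1}$ everywhere.
\end{proof}

\section{Removing roots}\label{s:roots}

In this section functions are defined on $J$ and take values in complex
Banach spaces. Given $L\ge2$ and $z\in\C$ with $\abs z<1$, let $T_zg$ be
the Taylor polynomial of $g$ at $\operatorname{Re}z$ of degree $L-1$. Put
$g[z]=(T_zg)(z)$. This depends continuously on $z$, and
$\abs{g[z]}\le C_L\norm g_L$.

\begin{lem}\label{l:div}
Let $q$ be $x-z$ or $(x-z)(x-\bar z)$. The functions $(g-T_zg)/q$ and
$(g-g[z])/(x-z)$ are smooth, and
\[
\norm*{\frac{g-T_zg}{q}}_{L-\deg q}\le C_L\norm g_L,\qquad
\norm*{\frac{g-g[z]}{x-z}}_{L-1}\le C_L\norm g_L.
\]
\end{lem}

\begin{proof}
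Smoothness is clear if $z$ is not real, and follows from Taylor's theorem
if it is. For $i\le L$, the $i$th derivative of $g-T_zg$ is at most
$\norm g_L\abs{x-\operatorname{Re}z}^{L-i}$. The $i$th derivative of
$1/q$ is at most a constant times $\abs{x-z}^{-i-\deg q}$. Since
$\abs{x-\operatorname{Re}z}\le\abs{x-z}$, Leibniz's rule gives the first
estimate. For the second, add the polynomial
$\bigl((T_zg)(x)-(T_zg)(z)\bigr)/(x-z)$.
\end{proof}

\begin{lem}\label{l:roots}
Given $d,m\ge1$, there are $L$, $\eps>0$ and $K$ with the following
property. Let $f\colon J\to\C$ be smooth, and suppose
$\norm{f-P}_L\le\eps$ for a polynomial $P$ of degree less than $d$ with
$\abs P=1$. Then
\[
f=u\prod_j(x-z_j),
\]
with fewer than $d$ factors, where $\abs{z_j}<1$, the function $u$ is
smooth, $\norm u_m\le K$, and $\abs u\ge1/K$ on $J'$. If $f\ge0$, the
same holds with $\prod_j\abs{x-z_j}^2$ in place of $\prod_j(x-z_j)$.
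\end{lem}

\begin{proof}
Write $P=a\prod(z-\zeta)$, so that $1\le\abs a\prod(1+\abs\zeta)$.
Suppose $\abs z\le1$ and $z$ has distance at least $\delta\le1$ from
every root. Then $\abs{z-\zeta}\ge\delta(1+\abs\zeta)/3$ for each root,
so $\abs{P(z)}\ge(\delta/3)^d$. Choose $R\in[2/3,1)$ such that the circle
$\abs z=R$ has distance at least $1/(6d)$ from every root. On this circle
$\abs{P(z)}\ge c:=(18d)^{-d}$.

We use induction on $d$. We take $L\ge\max(d,m,2)$, and at least two more
than the value for $d-1$. We then take $\eps$ small. If $P$ has no root
in the disc $\abs z<R$, then $\abs{P(x)}\ge c$ on $J'$, and $u=f$ will
do. This covers the case $d=1$.

Otherwise put $g=f-P$. The continuous function $f[z]=P(z)+g[z]$ differs
from $P(z)$ by $O(\eps)$. It therefore has the same nonzero winding
number on the circle, and vanishes at some $z$ with $\abs z<R$. Thus
$q=x-z$ divides $T_zf$.

If $f\ge0$, take $q=(x-z)(x-\bar z)$ instead. This also divides $T_zf$.
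Indeed, if $z$ is not real, then $\bar z$ is a second root of the real
polynomial $T_zf$. If $z$ is real, it is an interior minimum of $f$, so
$f(z)=f'(z)=0$.

Let $P_1$ and $P_2$ be the quotients of $P$ and $T_zg$ in Euclidean
division by $q$. Then $P+T_zg=q(P_1+P_2)$ and $\abs{P_2}=O(\eps)$. Hence
$qP_1=P+O(\eps)$, and $\abs{P_1}$ lies between two positive constants.
Moreover
\[
f/q-P_1=P_2+(g-T_zg)/q,
\]
which is $O(\eps)$ in the norm $\norm\cdot_{L-2}$ by Lemma~\ref{l:div}.
Apply the induction hypothesis to $f/(\abs{P_1}q)$. In the second case
this function is again nonnegative.
\end{proof}

The next lemma cancels a root without lengthening a factorization.

\begin{lem}\label{l:cancel}
Given $k,s,m$ and $K$, there is $K'$ with the following property. Let $X$
be a complex Banach space, let $G\subseteq J\times\C^k$ and
$H\subseteq J\times X$ be closed subbundles, and let $\abs z<1$. Suppose
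$b\colon J\to X^k$ is smooth and $(x-z)b$ has a factorization of length
$s$. Suppose also that $b$ and all the factors have
$\norm\cdot_{2m+2}\le K$. Then $b$ has a factorization of length $s$
whose factors have $\norm\cdot_m\le K'$.
\end{lem}

\begin{proof}
Put $L=2m+2$ and $y=\abs{\operatorname{Im}z}$. Below, $C$ denotes
constants depending only on $k,s,m,K$. Write $(x-z)b=\sum e_jc_j$.

The span of the vectors $c_j[z]$ has dimension at most $s$. It therefore
carries a Hermitian norm that agrees with the given norm up to a factor
depending only on $s$. Apply a constant unitary matrix to the $c_j$ and
its inverse to the $e_j$. In this way we may assume that the vectors
$\xi_j=c_j[z]$ are mutually orthogonal. Put $\alpha_j=e_j[z]$.

By Lemma~\ref{l:div},
\[
e_j=\alpha_j+(x-z)\hat e_j,\qquad c_j=\xi_j+(x-z)\hat c_j,
\]
where $\norm{\hat e_j}_{L-1}$ and $\norm{\hat c_j}_{L-1}$ are at most
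$C$. Therefore
\[
\sum\alpha_j\xi_j=(x-z)v,\qquad
v=b-\sum(\hat e_jc_j+\alpha_j\hat c_j),\qquad\norm v_{L-1}\le C.
\]
If $y>0$, evaluating $v^{(L-1)}$ at $\operatorname{Re}z$ shows that
$\abs{\sum\alpha_j\xi_j}\le Cy^L$. If $y=0$, the sum is zero. By
orthogonality, $\abs{\alpha_j}\abs{\xi_j}\le Cy^L$ for each $j$. So one
of $\abs{\alpha_j}$ and $\abs{\xi_j}$ is at most $Cy^{m+1}$.

For $y>0$ we have $\norm{1/(x-z)}_m\le m!\,y^{-m-1}$. It follows, in all
cases, that for each $j$ one of $e_j/(x-z)$ and $c_j/(x-z)$ is smooth
with $\norm\cdot_m\le C$. Divide that factor by $x-z$. The quotient is
still a section, because $G$ and $H$ are closed.
\end{proof}

\section{The Main Theorems}

\begin{thm}\label{t:squares}
Every nonnegative $f\in C^\infty(\R)$ can be written as $f=g_1^2+g_2^2$
with $g_1,g_2\in C^\infty(\R)$.
\end{thm}

\begin{proof}
We look for a smooth $g\colon\R\to\C$ with $\abs g^2=f$. We begin with a
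local statement.

Fix $m\ge1$. Let $\beta\ge0$ be $(d_m,L_m,\eps_m)$-polynomial with model
$P$. Let $J_-\subseteq[-\frac13,-\frac1{15}]$ and
$J_+\subseteq[\frac1{15},\frac13]$ be closed intervals of length at least
$\frac1{15}$, and let $t_\pm$ be a point where $\beta$ attains its
maximum on $J_\pm$. We claim that, for suitable $L_m,\eps_m,K_m$
depending only on $m$, there is a smooth $\gamma\colon J'\to\C$ with
\begin{equation}\label{e:gamma}
\abs\gamma^2=\beta,\qquad\norm\gamma_m\le K_m\abs P^{1/2},\qquad
\gamma\text{ real and positive near }t_\pm.
\end{equation}

We may assume $\abs P=1$. Lemma~\ref{l:roots} gives
$\beta=u\prod\abs{t-z_j}^2$, with $u$ bounded below on $J'$. The function
$\gamma_0=\sqrt u\,\prod(t-z_j)$ has the first two properties.

The maximum modulus of $P$ on $J_\pm$ is bounded below in terms of $m$.
If $\eps_m$ is small, so is $\beta(t_\pm)$. Since $\gamma_0'$ is bounded,
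$\abs{\gamma_0}$ is bounded below on the intervals
$\abs{t-t_\pm}\le\delta$, for some $\delta<\frac1{15}$ depending only on
$m$. On each of them write $\gamma_0=\abs{\gamma_0}e^{i\theta}$, with
$\theta$ smooth and $\abs{\theta(t_\pm)}\le\pi$. Then
$\theta'=\operatorname{Im}(\gamma_0'/\gamma_0)$, so $\norm\theta_m$ is
bounded in terms of $m$. Multiply $\gamma_0$ by $e^{-i\psi\theta}$, where
$\psi$ is a fixed bump function for these two intervals, equal to $1$
near $t_\pm$. This proves the claim.

By Lemma~\ref{l:weights}(1) we may assume that $f\in\BC(\R;\R)$ and
$\norm f_{L_1}\le1$. Apply Proposition~\ref{p:scale} with $\ell=1$ and
the constants just found. For consecutive grid points, let $y_i$ be a
point where $f$ attains its maximum on the middle third of
$[x_i,x_{i+1}]$.

By \eqref{e:grid}, the claim applies to $\beta(t)=f(x_i+\rho_it)$, with
$m=m_i$ and with $t_-,t_+$ corresponding to $y_{i-1},y_i$. Call the
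resulting function $\gamma_i$, and define
\[
g(x)=\gamma_i\Bigl(\frac{x-x_i}{\rho_i}\Bigr)\qquad(y_{i-1}\le x\le y_i).
\]
Put $g=0$ off $\Omega$. Then $\abs g^2=f$ everywhere.

Near each $y_i$ we have $f>0$, and both definitions of $g$ equal
$\sqrt f$. So $g$ is smooth on $\Omega$. If $m_i>1$, then \eqref{e:gamma}
and Proposition~\ref{p:scale}(3) give $\abs{g^{(j)}}\le2^{-m_i}$ on
$[y_{i-1},y_i]$ for $j\le m_i$. By Lemma~\ref{l:glue}, $g$ is smooth on
$\R$.
\end{proof}

\begin{thm}\label{t:factor}
Let $N$ be a one-dimensional manifold and $X$ a real Fr\'echet space. Let
$G\subseteq N\times\R^k$ and $H\subseteq N\times X$ be closed subbundles.
Every smooth map $N\to X^k$ that belongs to $(G,H)$ has a factorization
of length at most $2^{k+3}$.
\end{thm}

We derive the algebraic consequences first.

\begin{cor}\label{c:alg}
Let $N$ be a one-dimensional manifold and let $A=C^\infty(N)$.
\begin{enumerate}
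\item For every Fr\'echet space $X$, the $A$-module $C^\infty(N;X)$ is
flat.
\item Every countable set of smooth sections of a closed subbundle $G$ of
$N\times\R^k$ lies in a finitely generated module of smooth sections of
$G$.
\item The weak global dimension of $A$ is $2$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1), take $G_x=\{v:a(x)\cdot v=0\}$ and $H=N\times X$ in the theorem,
and use the equational criterion. For (2), take $X=\R^{\mathbb N}$.

For the upper bound in (3), it suffices to show that the kernel $Z$ of
any map $a\colon A^k\to A$ is flat. Suppose $\sum_{i=1}^pr_ib^{(i)}=0$,
with $r_i\in A$ and $b^{(i)}\in Z$. Apply the theorem to the matrix with
columns $b^{(i)}$, taking $X=\R^p$, the same $G$, and
$H_x=\{\xi:\xi\cdot r(x)=0\}$. The result is the equational criterion for
$Z$.

For the lower bound, work in a chart. Let $f$ and $h$ be positive on
$(0,1)$ and $(-1,0)$ respectively, and zero elsewhere. If the ideal $fA$
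were flat, the relation $hf=0$ would give $e\in A$ with $ef=f$ and
$eh=0$. Such an $e$ is discontinuous at $0$.
\end{proof}

Part (2) complements \cite[Section~5]{DLPR}, where it is shown that the
whole module of sections need not be finitely generated, even on the
line.

We make three reductions in the proof of Theorem~\ref{t:factor}.

First, cover $N$ by a locally finite family of arcs that splits into two
families of disjoint arcs. Use a partition of unity to write $b$ as a sum
of maps, each with compact support in one arc. Given factorizations of
these maps, cut off both factors inside the arc and add over each family.
At the cost of doubling the length, we may thus assume that $N=\R$ and
that $b$ has compact support.

Second, let $p_1\le p_2\le\cdots$ be seminorms defining the topology of
$X$. Choose $w_n>0$ with $w_np_n(b_i^{(j)}(x))\le1$ for all $i$, all $x$
and all $j\le n$. The vectors $\xi$ with $\sup_nw_np_n(\xi)<\infty$ form
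a Banach space, continuously included in $X$. Every derivative of $b$ is
bounded in this space, so by Taylor's theorem $b$ is smooth as a map into
it. We may therefore assume that $X$ is a Banach space.

Third, we may complexify $X$, $G$ and $H$. Taking the real part of a
complex factorization doubles the length again.

It now suffices to prove the following proposition. Its estimate is
needed for the induction.

\begin{prop}\label{p:factor}
Put $s_k=2^{k+1}-2$. Given $k\ge0$ and $\ell\ge1$, there are $L$ and $C$
with the following property. Let $X$ be a complex Banach space, and let
$G\subseteq\R\times\C^k$ and $H\subseteq\R\times X$ be closed subbundles.
If $b\in\BC(\R;X^k)$ belongs to $(G,H)$ and $\norm b_L\le1$, then $b$ has
a factorization of length $s_k$ whose factors have $\norm\cdot_\ell\le C$.
\end{prop}

\begin{proof}
The case $k=0$ is trivial. Assume the proposition for $k-1$ and all
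$\ell$.

We first prove a local statement. For each $m$ there are $L_m$, $\eps_m$
and $K'_m$, depending only on $k$ and $m$, with the following property.
If $\beta$ belongs to a pair $(G,H)$ and is $(d_m,L_m,\eps_m)$-polynomial
with model $P$, then on $J'$ it has a factorization of length $s_{k-1}+1$
whose factors satisfy
\[
\norm\cdot_m\le K'_m\abs P^{1/2}.
\]

We may assume $\abs P=1$. Let $n$ be the integer obtained from $m$ by
applying the map $j\mapsto2j+2$ a total of $d_m$ times. Take $L_m\ge n$
large enough, and $\eps_m$ small enough, for Lemma~\ref{l:roots} and the
induction hypothesis to give estimates in the norm $\norm\cdot_n$.

By the Hahn--Banach theorem, there are an index $i$ and a functional
$\lambda$ of norm $1$ on $X$ with $\abs{\lambda(P_i)}=1$. Put
\[
e=\bigl(\lambda(\beta_1),\dots,\lambda(\beta_k)\bigr),\qquad
f=\lambda(\beta_i).
\]
Then $e$ is a section of $G$. The map $f\beta-e\beta_i$ belongs to
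$(G,H)$, and its $i$th component is zero. Multiply it by a fixed bump
function that is $1$ on $J$ and has support in $(-2,2)$. The induction
hypothesis applies to the product, with the subbundle $G\cap\{v_i=0\}$.
Adding back the term $e\beta_i$, we obtain on $J$ a factorization of
$f\beta$ of length $s_{k-1}+1$, with factors bounded in $\norm\cdot_n$.

By Lemma~\ref{l:roots}, $f=u\prod(t-z_j)$, with fewer than $d_m$ factors
and with $\norm u_n$ bounded. Remove the factors $t-z_j$ one at a time,
using Lemma~\ref{l:cancel}. This gives a factorization of $u\beta$ of the
same length, with factors bounded in $\norm\cdot_m$. Dividing by $u$ on
$J'$ proves the local statement.

Now apply Proposition~\ref{p:scale}, with $K_m$ a sufficiently large
multiple of $K'_m$, and put $L=L_\ell$. For each grid point $x_i$, the
local statement gives a factorization $b=\sum_je_{ij}c_{ij}$ on
$[x_i-\rho_i/2,\,x_i+\rho_i/2]$. This interval contains the support of
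$\chi_i$. By \eqref{e:chi} and Leibniz's rule, we can choose $K_m$, in
terms of $k$ and $m$ alone, so that
\[
\norm{\chi_ie_{ij}}_{m},\ \norm{\chi_ic_{ij}}_{m}
\le K_m\abs{P_{x_i}}^{1/2}\rho_i^{-m},\qquad m=m_i.
\]
The right side is at most $2^{-m}$ if $m>\ell$, and is bounded if
$m=\ell$.

For $\sigma=0,1$, put
\[
e_j^\sigma=\sum\chi_ie_{ij},\qquad c_j^\sigma=\sum\chi_ic_{ij},
\]
summing over the grid points of index $i\equiv\sigma\pmod2$ in all
components of $\Omega$. The terms of each sum have disjoint supports. By
Lemma~\ref{l:glue}, the sums are smooth. They are sections of $G$ and
$H$, and they are bounded in $\norm\cdot_\ell$ because $m_i\ge\ell$.
Finally,
\[
\sum_{\sigma,j}e_j^\sigma c_j^\sigma=\sum_i\chi_i^2\,b=b.
\]
This factorization has length $2(s_{k-1}+1)=s_k$.
\end{proof}

Theorem~\ref{t:factor} follows, since $4s_k\le2^{k+3}$. We have not tried
to minimize this number. What matters is that it does not depend on the
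order of smoothness, and the next section shows that this independence is
lost in dimension two.

\section{Flatness of Submersions}

\begin{thm}\label{t:flat}
Let $\pi\colon M\to N$ be a submersion, and let $n=\dim N$.
\begin{enumerate}
\item $C^\infty(M)$ is flat over $C^\infty(N)$ if and only if $n\le1$ or
the fibers of $\pi$ are finite sets of bounded cardinality.
\item For $p\in M$, the ring of smooth germs at $p$ is flat over the ring
of smooth germs at $\pi(p)$ if and only if $n\le1$ or $\dim M=n$.
\end{enumerate}
\end{thm}

Nonflatness in target dimension at least three is due to Zeng \cite{Ze},
in whose work local ideals of growing order are placed at a sequence of
points of $\R^3$. We also use relations of growing order in three
variables. To reach dimension two we freeze the third variable at a small
constant, and repeat each order infinitely often while that constant
tends to zero.

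For $D\ge2$, put
\[
a_D(x,y,t)=\bigl(x^D,\ y^D,\ t^D,\ (x+y+t)^D\bigr).
\]
A \textbf{relation of degree $j$} is a vector $R$ of four forms of degree
$j$ with $a_D\cdot R=0$.

\begin{lem}\label{l:syz}
There is no nonzero relation of degree $D-2$. There are relations
$R_{D,1},\dots,R_{D,D}$ of degree $D-1$ whose restrictions to $t=0$ are
linearly independent.
\end{lem}

\begin{proof}
Let $S=\R[x,y,t]/(x^D,y^D,t^D)$, the cohomology ring of
$(\C P^{D-1})^3$. By the hard Lefschetz theorem (see Stanley \cite{St}),
multiplication by $(x+y+t)^{3D-3-2j}$ is a bijection $S_j\to S_{3D-3-j}$
for $2j\le3D-3$. Taking $j=D-2$ shows that multiplication by $(x+y+t)^D$
is injective on forms of degree $D-2$, regarded as elements of $S$. So
the last entry of a relation of degree $D-2$ is zero. Comparing monomials
shows that the other entries are zero too.

The relations of degree $D-1$ form a space of dimension at least
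\[
4\binom{D+1}2-\binom{2D+1}2=D.
\]
One that vanishes at $t=0$ is $t$ times a relation of degree $D-2$, and
hence is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:flat}]
If $n=0$, the ring $C^\infty(N)$ is a product of fields, so every module
is flat. In the remaining cases we test relations $(a\circ\pi)\cdot b=0$,
with $a\in C^\infty(N)^k$ and $b\in C^\infty(M)^k$.

\medskip
\emph{The case $n=1$.} Cover $M$ by a locally finite family of charts
$U_\alpha\cong I_\alpha\times\R^q$ in which $\pi$ is the projection. Let
$\theta_\alpha$ be a subordinate partition of unity with compact
supports. Together, the maps $\theta_\alpha b$ define a smooth map
$N\to X^k$, where $X=\prod_\alpha C^\infty(\R^q)$ is a Fr\'echet space.

By Corollary~\ref{c:alg}(1), there are finitely many $e_j$, independent
of $\alpha$, with $a\cdot e_j=0$ and
$\theta_\alpha b=\sum_j(e_j\circ\pi)c_{j\alpha}$ on $U_\alpha$. Take
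$\theta'_\alpha$ with compact support in $U_\alpha$ and equal to $1$ on
the support of $\theta_\alpha$. Then
\[
b=\sum_j(e_j\circ\pi)\sum_\alpha\theta'_\alpha c_{j\alpha},
\]
as required. Applying this to neighborhoods gives flatness for germs when
$n=1$. When $\dim M=n$, the two rings of germs are isomorphic.

\medskip
\emph{Fibers with at most $d$ points.} Here $\pi$ is a local
diffeomorphism. We first cover $M$ by finitely many open sets on which
$\pi$ is injective.

By dimension theory \cite{En}, there is a locally finite open cover
$V_1,V_2,\dots$ of $M$, of multiplicity at most $n+1$, with $\pi$
injective on each member, and with compact sets $F_\alpha\subset V_\alpha$
that still cover $M$. Put $Q=d(n+1)^2+1$. By induction on $\alpha$, we
choose open sets $O_{\alpha,1},\dots,O_{\alpha,Q}$ that cover
$\pi(F_\alpha)$. We require their closures to be compact subsets of
$\pi(V_\alpha)$, to have multiplicity at most $n+1$, and to satisfy
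$\overline O_{\alpha,i}\cap\overline O_{\alpha',i}=\emptyset$ for
$\alpha'<\alpha$.

This is possible because a point of $N$ lies in at most $d(n+1)$ of the
sets $\pi(V_{\alpha'})$, and hence in fewer than $Q$ of the earlier
closures. The $Q$ open sets
$\pi(V_\alpha)\setminus\bigcup_{\alpha'<\alpha}\overline O_{\alpha',i}$
therefore cover the compact set $\pi(F_\alpha)$. As this set has
dimension at most $n$, they can be shrunk as required. The sets
\[
U_i=\bigcup_\alpha V_\alpha\cap\pi^{-1}(O_{\alpha,i})
\]
cover $M$, and $\pi$ is injective on each of them.

Regard $b|_{U_i}$ as a function on $\pi(U_i)$. By
Lemma~\ref{l:weights}(2), there is $w_i$, positive on $\pi(U_i)$, such
that $e_i=w_ib$ extends smoothly by zero to $N$. Then $a\cdot e_i=0$. If
$\theta_i$ is a partition of unity subordinate to the $U_i$, we have
\[
b=\sum_i(e_i\circ\pi)\,\frac{\theta_i}{w_i\circ\pi}.
\]

\medskip
\emph{The case $n\ge2$, with fibers of unbounded cardinality.} This
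includes the case of infinite fibers. The points of $N$ with at least $D$
preimages form a nonempty open set, which decreases with $D$. We can
therefore choose disjoint coordinate balls $W_D\subset N$ for $D\ge2$,
each with smooth sections $\sigma_{D,1},\dots,\sigma_{D,D}$ of $\pi$
whose images are disjoint.

Inside a compact subset of $W_D$, choose infinitely many disjoint balls
$B_{D,i}$ with centers $p_{D,i}$. On $B_{D,i}$, let $x$ and $y$ be the
first two coordinates of $W_D$, translated so as to vanish at $p_{D,i}$.
Let $\psi_{D,i}$ be a bump function supported in $B_{D,i}$ and equal to
$1$ near $p_{D,i}$. For $j\le D$, let $\psi_{D,i,j}$ be bump functions on
$M$ with disjoint compact supports in $\pi^{-1}(B_{D,i})$, equal to $1$
near $\sigma_{D,j}(p_{D,i})$. Define
\begin{align*}
a&=\sum_{D,i}\eps_{D,i}\,\psi_{D,i}\;a_D(x,y,\eps_{D,i}^2),\\
b&=\sum_{D,i,j}\eps_{D,i}\,\psi_{D,i,j}\;
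\bigl(R_{D,j}(x,y,\eps_{D,i}^2)\circ\pi\bigr).
\end{align*}

The seminorms of $\psi_{D,i}\,a_D(x,y,t)$ are bounded for $0\le t\le1$,
and likewise for the terms of $b$. By the principle of Section~2, we can
choose $0<\eps_{D,i}<1/i$ so that both series converge to smooth maps. We
also require that $\psi_{D,i}=1$ on the ball of radius $\eps_{D,i}^2$
about $p_{D,i}$. Clearly $(a\circ\pi)\cdot b=0$.

Suppose that $b=\sum_{l=1}^s(e_l\circ\pi)c_l$ with $a\cdot e_l=0$. Fix
$D>s$,,and work in the $(x,y)$-plane through $p_{D,i}$. Write
$\eps=\eps_{D,i}$, $t=\eps^2$ and $c_{lj}=c_l\circ\sigma_{D,j}$. The
derivatives of $e_l$ and $c_{lj}$ on $B_{D,i}$ are bounded independently
of $i$, and so are the constants in the $O$-terms below.

Let $\tau_l$ be the Taylor polynomial of $e_l$ at the origin of degree
$D-2$. For $(u,v)$ in the unit disc we have
$a_D(u,v,1)\cdot e_l(tu,tv)=0$, and hence
\[
a_D(u,v,1)\cdot\tau_l(tu,tv)=O(t^{D-1}).
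\]
By Lemma~\ref{l:syz}, multiplication by $a_D(u,v,1)$ is injective on
vectors of polynomials of degree at most $D-2$. So the coefficients of
$\tau_l(tu,tv)$, as a polynomial in $u$ and $v$, are $O(t^{D-1})$. It
follows that all coefficients of $\tau_l$ are $O(t)$.

Near the origin, $\eps R_{D,j}(x,y,t)=\sum_le_lc_{lj}$. Let $h_l$ be the
homogeneous part of degree $D-1$ in the Taylor series of $e_l$. Comparing
terms of that degree and dividing by $\eps$ gives
\[
R_{D,j}(x,y,0)=\sum_{l=1}^s\frac{c_{lj}(0)}{\eps}\,h_l+O(\eps),
\qquad j=1,\dots,D.
\]
Thus $D$ fixed, linearly independent vectors lie within $O(\eps)$ of a
subspace of dimension at most $s<D$. Letting $i\to\infty$ gives a
contradiction.

Finally, if $\dim M>n$, we can choose the balls and sections so that
$\sigma_{D,j}(W_D)$ shrinks to $p$ as $D\to\infty$. A factorization of
germs would hold on these sets for all large $D$, and the same
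contradiction results. This completes the proof of (2).
\end{proof}

The theorem shows, for example, that $C^\infty(\R)$ is flat over
$C^\infty(S^1)$ for the universal covering, while $C^\infty(\R^2)$ is not
flat over $C^\infty(S^1\times S^1)$.

To finish, we note that Theorem~\ref{t:squares} is also special to the
line. The following example is in the spirit of \cite{BBCP}, and we do
not claim it as new. Let
\[
S(x,y,t)=x^4y^2+x^2y^4+t^6-3x^2y^2t^2.
\]
This is Motzkin's form: it is nonnegative, but $S(u,v,1)$ is not a sum of
squares of polynomials \cite{BCR}.

Take nonnegative bump functions $\psi_i$ with disjoint supports in a
bounded part of $\R^2$, where $\psi_i=1$ near a point $p_i$. Put
$f=\sum_it_i\psi_i\,S(\,\cdot-p_i,\,t_i)$. Choose $t_i\to0$ so fast that
$f$ is smooth and $\psi_i=1$ within distance $it_i$ of $p_i$.

Suppose $f$ were a finite sum $\sum g_l^2$ with each $g_l$ smooth. On the
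disc of radius $i$, the squares of the functions
$t_i^{-7/2}g_l(p_i+t_i(u,v))$ would add up to $S(u,v,1)$, and the fourth
derivatives of these functions would be $O(t_i^{1/2})$. Along a
subsequence they would converge to polynomials, which is impossible.

\begin{thebibliography}{99}

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic
Geometry}, Springer, 1998.

\bibitem{Bo} J.-M. Bony, \emph{Sommes de carr\'es de fonctions
d\'erivables}, Bull. Soc. Math. France \textbf{133} (2005), 619--639.

\bibitem{BBCP} J.-M. Bony, F. Broglia, F. Colombini and L. Pernazza,
\emph{Nonnegative functions as squares or sums of squares}, J. Funct.
Anal. \textbf{232} (2006), 137--147.

\bibitem{Br} G. W. Brumfiel, \emph{Partially Ordered Rings and
Semi-Algebraic Geometry}, Cambridge University Press, 1979.

\bibitem{DLPR} L. D. Drager, J. M. Lee, E. Park and K. Richardson,
\emph{Smooth distributions are finitely generated}, Ann. Global Anal.
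Geom. \textbf{41} (2012), 357--369.

\bibitem{En} R. Engelking, \emph{Theory of Dimensions, Finite and
Infinite}, Heldermann, 1995.

\bibitem{FP} C. Fefferman and D. H. Phong, \emph{On positivity of
pseudo-differential operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{75}
(1978), 4673--4674.

\bibitem{Gl} G. Glaeser, \emph{Racine carr\'ee d'une fonction
diff\'erentiable}, Ann. Inst. Fourier \textbf{13} (1963), 203--210.

\bibitem{Ma} B. Malgrange, \emph{Ideals of Differentiable Functions},
Oxford University Press, 1966.

\bibitem{MO} \emph{Are submersions of differentiable manifolds flat
morphisms?}, question on MathOverflow.

\bibitem{Mat} H. Matsumura, \emph{Commutative Ring Theory}, Cambridge
University Press, 1986.

\bibitem{Ni} L. Nirenberg, \emph{A proof of the Malgrange preparation
theorem}, Lecture Notes in Math. \textbf{192}, Springer, 1971, 97--105.

\bibitem{St} R. P. Stanley, \emph{Weyl groups, the hard Lefschetz
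theorem, and the Sperner property}, SIAM J. Algebraic Discrete Methods
\textbf{1} (1980), 168--184.

\bibitem{Ze} Q. Zeng, \emph{Nonflatness of smooth submersions in target
dimension at least three}, arXiv:2612.02522 (2026).

\end{thebibliography}

\end{document}
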